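\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper, hmargin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\nb}{\overline{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{Linear foliations and the bimeromorphic Kodaira problem}
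\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bimeromorphic Kodaira problem has a negative answer in every dimension $n\ge 5$: there is a compact K\"ahler $n$-fold none of whose K\"ahler bimeromorphic models has the rational cohomology algebra of a projective manifold. The examples are projectivisations of rank two sheaves on complex tori. We study such sheaves through their discriminant transverse to a linear foliation. On a simple non-projective torus of dimension three this invariant vanishes for a foliation with dense leaves, which forces Hermitian-Einstein connections to be basic. We deduce a classification of reflexive sheaves on these tori, and show that their projectivisations have algebraic approximations. In dimension four we construct a sheaf whose transverse discriminants are positive, and this leads to the counterexamples.
\end{abstract}

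\maketitle

\section{Introduction}

In this paper we use linear foliations of complex tori to study the bimeromorphic Kodaira problem. Recall that an {\em algebraic approximation} of a compact K\"ahler manifold $X$ is a deformation of $X$ in which there are projective fibres arbitrarily close to $X$. Kodaira proved that every compact K\"ahler surface has one \cite{kod}. The same is true of threefolds by a theorem of Lin \cite{lin}, which builds on \cite{graf,chl}. In every dimension at least four, Voisin found compact K\"ahler manifolds which do not even have the homotopy type of a projective manifold \cite{v04}.

Her first examples are blow-ups of tori, and tori do have algebraic approximations. This led to the {\em bimeromorphic Kodaira problem}: is every compact K\"ahler manifold bimeromorphic to one which can be deformed to a projective manifold? Voisin showed that the answer is again negative in large dimensions \cite{v06}. Her examples have even dimension, at least eight. To the best of our knowledge the problem has remained open in dimensions four to seven.

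A natural place to look for counterexamples is among fibrations in projective spaces over a torus. This was proposed by Demailly, Eckl and Peternell \cite{dep}, who showed that certain candidates built from three line bundles on a three-dimensional torus do have algebraic approximations. We consider arbitrary coherent sheaves.

\begin{definition}
Let $\cE$ be a coherent sheaf of rank $r\ge 2$ on a complex torus $T$. We write $X_\cE$ for a desingularisation of the component of $\PP(\cE)$ which dominates $T$, obtained by blowing up over the locus where $\cE$ is not locally free.
\end{definition}

Since $X_\cE\to T$ is a projective morphism, $X_\cE$ is a compact K\"ahler manifold. It has dimension $\dim T+r-1$, and its bimeromorphic class depends only on $\cE^{**}$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every $d\ge 4$ there is a coherent sheaf $\cE$ of rank two on a complex torus of dimension $d$ with the following property. If $M$ is a compact K\"ahler manifold bimeromorphic to $X_\cE$, then the graded algebra $H^*(M,\Q)$ is not isomorphic to the rational cohomology algebra of any projective manifold.
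\end{theorem}

\begin{corollary}
The bimeromorphic Kodaira problem has a negative answer in every dimension $n\ge5$, even at the level of homotopy types.
\end{corollary}

Over a simple torus of dimension three, that is, one with no proper non-zero subtorus, the answer is the opposite, whatever the rank.

\begin{theorem}\label{thm:approx}
Let $\cE$ be a coherent sheaf of rank at least two on a simple complex torus of dimension three. Then $X_\cE$ is bimeromorphic to a compact K\"ahler manifold which has an algebraic approximation.
\end{theorem}

Theorem \ref{thm:approx} rests on a description of all reflexive sheaves on such a torus.

\begin{theorem}\label{thm:structure}
Let $T$ be a simple non-projective complex torus of dimension three. Every reflexive sheaf on $T$ is locally free, and has a filtration by subbundles whose quotients admit projectively flat Hermitian metrics.
\end{theorem}

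For tori with no Hodge classes in degrees two and four, statements of this kind go back to Voisin \cite{v02} and Verbitsky \cite{ver04}. Their method is to find a K\"ahler class against which all discriminants vanish. On some of the tori in Theorem \ref{thm:structure} there is no K\"ahler class orthogonal to all Hodge classes of degree four.

Our approach to Theorems \ref{thm:approx} and \ref{thm:structure} comes from the foliated Hitchin-Kobayashi correspondence of Baraglia and Hekmati \cite{bh}. The point of their work is that Hermitian-Einstein theory can be carried out transverse to a Riemannian foliation whose leaves need not be closed, with Chern classes measured against the transverse Hermitian form. We apply this idea to linear foliations. The resulting invariant of a sheaf is its {\em transverse discriminant}.

When the transverse discriminant vanishes, a Hermitian-Einstein connection is forced to be basic, as in Verbitsky's work on elliptic fibrations \cite{ver05}. If the leaves are dense, the transverse Hermitian-Einstein equation then becomes an equation for commuting matrices. This proves Theorems \ref{thm:structure} and \ref{thm:approx}.

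For Theorem \ref{thm:main} we need a sheaf whose discriminant makes the torus rigid. We arrange this by applying Serre's construction to a union of subtori in the four-dimensional torus used in \cite{v04}. This half of the paper is cohomological and needs no gauge theory. It uses Voisin's tori, and the device due to Deligne of recognising Hodge substructures as components of algebraic sets defined by the cup product \cite{v04}. The new point is that the subtori are recorded in the second Chern class of a rank two sheaf, where no bimeromorphic modification can erase them.

We do not settle the bimeromorphic Kodaira problem in dimension four, which is now the only remaining case. Theorem \ref{thm:approx} excludes one natural family of candidates there.

The paper is arranged as follows. Section \ref{sec:tg} introduces the transverse discriminant and treats the case where it vanishes. Section \ref{sec:three} contains the proofs of Theorems \ref{thm:structure} and \ref{thm:approx}. In Section \ref{sec:four} we construct a sheaf with positive transverse discriminants, and in Section \ref{sec:kodaira} we prove Theorem \ref{thm:main}.

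\section{Transverse geometry on complex tori}\label{sec:tg}

\subsection{Linear foliations}

Let $T=V/\Lambda$ be a complex torus of dimension $d$. We identify cohomology classes on $T$ with constant forms. Hodge classes are rational, and $\NS(T)$ is the $\Q$-vector space of Hodge classes of degree two.

A complex subspace $\ell\subset V$ of codimension two defines a {\em linear foliation} of $T$. A flat metric makes it a taut Riemannian foliation. The transverse K\"ahler form $\omega_\ell$ is a constant semipositive $(1,1)$-form with kernel $\ell$. The leaves are dense if and only if no non-zero rational linear form on $\Lambda\otimes\R$ vanishes on $\ell$.

Let $\cE$ be a coherent sheaf of rank $r$ which is locally free outside an analytic set $Z$ of codimension at least three. The restriction $H^k(T,\Q)\to H^k(T\setminus Z,\Q)$ is bijective for $k\le4$. The bundle on $T\setminus Z$ therefore has classes $c_1(\cE)$, $c_2(\cE)$ and
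\[
\Delta(\cE)=2r\,c_2(\cE)-(r-1)\,c_1(\cE)^2
\]
in the rational cohomology of $T$.

\begin{definition}
Suppose $d=3$ or $4$. The {\em transverse discriminant} of $\cE$ is the number $\int_T\Delta(\cE)\wedge\omega_\ell^{d-2}$.
\end{definition}

\subsection{Subvarieties}

We use the following theorem of Ueno \cite[\S10]{ueno}. Let $Y\subseteq T$ be an irreducible analytic subset, and let $B$ be the largest subtorus whose translations preserve $Y$. Then $Y/B$ lies in a translate of an abelian subvariety $A\subseteq T/B$.

\begin{lemma}\label{lem:sub}
\leavevmode
\begin{itemize}
\item[(i)] If no quotient of $T$ contains a non-zero abelian variety, then every irreducible analytic subset of $T$ is a translate of a subtorus.
\item[(ii)] If no non-zero quotient of $T$ is an abelian variety, then $T$ contains no divisor, and every irreducible analytic subset of codimension two is a translate of a subtorus.
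\end{itemize}
\end{lemma}
\begin{proof}
In (i) we have $A=0$. In (ii), let $Y$ have codimension one or two. The subtorus $A$ has codimension at least two in $T/B$, since otherwise $T$ would have a non-zero projective quotient. Hence $Y/B$ is a translate of $A$, and the codimension is two.
\end{proof}

\subsection{Basic connections}

\begin{definition}
A holomorphic vector bundle on $T$ is {\em elementary of slope $\mu$} if it has a Hermitian metric whose Chern curvature is $-2\pi i\mu\cdot Id$, where $\mu$ is a constant form. Then $\mu\in\NS(T)$.
\end{definition}

We need the theorem of Bando and Siu \cite{bs}: a stable reflexive sheaf on a compact K\"ahler manifold has, on its locally free locus, a Hermitian-Einstein metric with square integrable curvature.

\begin{proposition}\label{prop:basic}
Let $\dim T=3$, and let $\cE$ be a reflexive sheaf of rank $r$ with no coherent subsheaf of rank strictly between $0$ and $r$. Then $\Delta(\cE)$ is a Hodge class. If the transverse discriminant of $\cE$ vanishes for a linear foliation with dense leaves, then $\cE$ is an elementary bundle.
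\end{proposition}
\begin{proof}
Choose linear coordinates with $\omega_\ell=i(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2)$, and give $T$ the K\"ahler form $\omega_\ell+i\,dz_3\wedge d\bar z_3$. The sheaf $\cE$ is stable, and it is locally free outside a finite set $Z$. Equip it with a Bando-Siu metric. Let $F^0$ be the trace-free part of the curvature, and put $F_{ab}=F^0(\partial/\partial z_a,\partial/\partial\bar z_b)$. Then $F_{ab}^*=F_{ba}$ and $\sum_aF_{aa}=0$.

{\em Step 1: the Chern-Weil formula.} The form $\tau=\tr(F^0\wedge F^0)$ is integrable and of type $(2,2)$. On $T\setminus Z$ it represents $c\,\Delta(\cE)$ for a constant $c\ne0$. Let $\beta$ be a constant $2$-form. Near each point of $Z$ write $\beta=d\lambda$, with $\lambda$ vanishing at that point. Let $\chi_\epsilon$ be a cut-off function supported within distance $\epsilon$ of $Z$, equal to $1$ near $Z$, with $|d\chi_\epsilon|\le C/\epsilon$. The forms $\beta-d(\chi_\epsilon\lambda)$ are cohomologous to $\beta$, vanish near $Z$, and are uniformly bounded. Dominated convergence gives
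\[
\int_{T\setminus Z}\tau\wedge\beta=c\int_T\Delta(\cE)\wedge\beta .
\]
Taking $\beta$ of type $(2,0)$ or $(0,2)$ shows that $\Delta(\cE)$ is a Hodge class.

{\em Step 2: the connection is basic.} Up to a non-zero constant, $\tau\wedge\omega_\ell$ is the volume form multiplied by
\[
\tr\big((F_{11}+F_{22})F_{33}\big)-|F_{13}|^2-|F_{23}|^2=-\sum_{a=1}^3|F_{a3}|^2 .
\]
If the transverse discriminant vanishes, then $F_{a3}=F_{3a}=0$ for all $a$. Thus the induced connection on $\End(\cE)$ is basic, and it satisfies the transverse Hermitian-Einstein equation $F_{11}+F_{22}=0$.

{\em Step 3: the transverse equation.} Let $\cA$ be the algebra of basic sections of $\End(\cE)$ over $T\setminus Z$, that is, smooth sections killed by $\nabla_3$ and $\nb_3$. It is closed under adjoints. The norm of a basic section is constant along the leaves, and hence constant because the leaves are dense. So $\cA$ embeds in a single fibre as a $*$-subalgebra, and it is a finite product of matrix algebras. By the Bianchi identity, $F_{ab}\in\cA$.

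For $a=1,2$, the operators $\nabla_a$ and $\nb_a$ on $\End(\cE)$ commute with $\nabla_3$ and $\nb_3$. They therefore act on $\cA$ as derivations. Every derivation of $\cA$ is inner, so there are unique $B_a\in[\cA,\cA]$ with $\nb_a=\ad B_a$ on $\cA$. Taking adjoints gives $\nabla_a=-\ad B_a^*$. From $[\nb_1,\nb_2]=0$ we get $[B_1,B_2]=0$. From $[\nabla_a,\nb_b]=\ad F_{ab}$ we see that $F_{ab}+[B_a^*,B_b]$ is central in $\cA$.

A central element of $\cA$ is parallel. It extends to an endomorphism of the stable sheaf $\cE$, so it is a scalar. The elements just found are trace-free, and so $F_{ab}=-[B_a^*,B_b]$. As the $B_a$ commute, the Jacobi identity gives
\[
\tr\big([B_a^*,B_a][B_b^*,B_b]\big)=\big|[B_a^*,B_b]\big|^2 .
\]
Summing over $a,b\in\{1,2\}$, we obtain $\sum|F_{ab}|^2=|F_{11}+F_{22}|^2=0$. Thus $F^0=0$.

{\em Step 4: the singular points.} Rescale the metric by a function on $T\setminus Z$ so that it induces a smooth metric of constant curvature on the line bundle $\det\cE$. The curvature is now a constant form times the identity. On a small punctured ball around a point of $Z$, twisting by a trivial line bundle with a suitable smooth metric makes the connection flat. The punctured ball is simply connected, so $\cE$ has a parallel unitary frame there after twisting. By reflexivity $\cE$ is free on the whole ball, and the metric extends smoothly.
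\end{proof}

We also recall the cohomology of an elementary bundle. The argument is classical.

\begin{lemma}\label{lem:index}
Let $E$ be elementary of non-degenerate slope $\mu$, and let $q$ be the number of negative eigenvalues of $\mu$. Then $H^j(T,E)=0$ for $j\ne q$.
\end{lemma}
\begin{proof}
Choose flat unitary coordinates in which $[\nabla_a,\nb_b]=\lambda_a\delta_{ab}$. The Dolbeault Laplacian acts separately on the components $f\,d\bar z_I$. Such a component is harmonic exactly when $\nabla_af=0$ for $a\in I$ and $\nb_af=0$ for $a\notin I$. Since $\|\nabla_af\|^2-\|\nb_af\|^2=\lambda_a\|f\|^2$, a non-zero solution requires $I=\{a:\lambda_a<0\}$.
\end{proof}

\section{Simple tori of dimension three}\label{sec:three}

Throughout this section $T=V/\Lambda$ is simple, non-projective and of dimension three. We write $J$ for the complex structure on $\Lambda_\R=V$. By Lemma \ref{lem:sub} (i), every proper analytic subset of $T$ is finite. Every non-zero class in $\NS(T)$ is non-degenerate, since its kernel defines a subtorus.

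\subsection{A foliation adapted to the Hodge classes}

\begin{lemma}\label{lem:normal}
There are linear coordinates on $V$ in which every $\mu\in\NS(T)$ has the form
\begin{equation}\label{equ:normal}
\mu=a(\mu)\,i\,dz_3\wedge d\bar z_3+b(\mu)\,i\,dz_1\wedge d\bar z_2+\overline{b(\mu)}\,i\,dz_2\wedge d\bar z_1 ,
\end{equation}
and in which the $z_3$-axis $\ell$ defines a foliation with dense leaves. For $\omega_\ell=i(dz_1\wedge d\bar z_1+dz_2\wedge d\bar z_2)$, every Hodge class $\delta$ of degree four satisfies $\delta\wedge\omega_\ell=0$.
\end{lemma}
\begin{proof}
The lines with dense leaves form the complement of countably many proper linear subspaces of $\PP(V)$, so they are dense.

Suppose first that $\NS(T)=0$. A non-zero Hodge class of degree four is a non-zero Hodge class of degree two on the dual torus $\hat T$. It would define an isogeny $\hat T\to T$, and hence a non-zero class in $\NS(T)$. So there are no such classes, and any line with dense leaves will do.

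Now let $0\ne\theta\in\NS(T)$. The division algebra $\End(T)\otimes\Q$ acts on $\Lambda_\Q\cong\Q^6$. Its dimension divides $6$, so it is a field. Let $F$ be the subfield of elements which are self-adjoint for $\theta$. The map $\varphi\mapsto\theta(\varphi\,\cdot,\cdot)$ identifies $F$ with $\NS(T)$. We can write $\theta=\tr_{F/\Q}\theta_F$ with $\theta_F$ an $F$-bilinear symplectic form. Hence $\dim_F\Lambda_\Q$ is even, and $[F:\Q]$ is $1$ or $3$.

If $F=\Q$, we may assume that the Hermitian form of $\theta$ has signature $(2,1)$. Take for $\ell$ a positive line with dense leaves. Take the other two coordinate axes to be isotropic lines in $\ell^\perp$.

If $F$ is cubic, then $V$ splits according to the infinite places of $F$, and the splitting is orthogonal for every class in $\NS(T)$. A real place gives a complex line. If all three places were real, an element of $F$ with suitable signs would give a polarisation. So $V=\ell\oplus V'$, where $\ell$ belongs to the real place and $V'$ to the complex place. A generator of $F$ is diagonalisable on $V'$ with non-real eigenvalues. It is self-adjoint for every class in $\NS(T)$, so its eigenvectors in $V'$ are isotropic. This gives (\ref{equ:normal}). A non-zero rational linear form is the trace of a non-zero $F$-linear form, and so does not vanish on $\ell$. Hence the leaves are dense.

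In both cases, multiplication by $\theta$ is an isomorphism of Hodge structures $H^2(T)\to H^4(T)$, up to a Tate twist. Thus $\delta=\theta\wedge\mu$ for some $\mu\in\NS(T)$, and (\ref{equ:normal}) gives $\theta\wedge\mu\wedge\omega_\ell=0$.
\end{proof}

For $\mu\ne0$, both $a(\mu)$ and $b(\mu)$ are non-zero. The form $\mu$ has one negative eigenvalue if $a(\mu)>0$, and two if $a(\mu)<0$. In particular, the linear map $a:\NS(T)\to\R$ is injective.

\subsection{Reflexive sheaves}

We use Scheja's extension theorem \cite{sch}. If $E$ is a holomorphic vector bundle on a threefold and $Z$ is finite, then the restriction map on $H^1(\,\cdot\,,E)$ to the complement of $Z$ is bijective.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We show by induction on the rank that a reflexive sheaf $\cE$ is a vector bundle with a filtration whose quotients are elementary.

Let $\mathcal S\subseteq\cE$ be a saturated subsheaf of minimal positive rank. It is reflexive. By Proposition \ref{prop:basic} and Lemma \ref{lem:normal}, it is an elementary bundle. By induction, $Q=(\cE/\mathcal S)^{**}$ is a vector bundle with a filtration of the required kind. Outside a finite set, $\cE$ is an extension of $Q$ by $\mathcal S$. Scheja's theorem extends the extension class to $T$. The resulting vector bundle agrees with $\cE$ outside a finite set, and hence everywhere by reflexivity.
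\end{proof}

Let $E'$ and $E''$ be elementary of distinct slopes $\mu'$ and $\mu''$. By Lemma \ref{lem:index},
\begin{equation}\label{equ:ext}
\Ext^j(E'',E')=0\quad\text{unless}\quad
\begin{cases} j=1 \text{ and } a(\mu')>a(\mu''), \text{ or}\\ j=2 \text{ and } a(\mu')<a(\mu'').\end{cases}
\end{equation}
We may therefore interchange consecutive quotients of the filtration when they are in the wrong order. It follows that every vector bundle $E$ on $T$ has a filtration
\begin{equation}\label{equ:filt}
0=E_0\subset E_1\subset\dots\subset E_k=E
\end{equation}
in which $E_j/E_{j-1}$ is an iterated extension of elementary bundles of a single slope $\mu_j$, and $a(\mu_1)>\dots>a(\mu_k)$.

\subsection{Algebraic approximation}

\begin{lemma}\label{lem:conn}
An iterated extension of elementary bundles of slope $\mu$ has a connection, compatible with its holomorphic structure, whose curvature is $-2\pi i\mu\cdot Id$.
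\end{lemma}
\begin{proof}
Identify the bundle smoothly with the sum of its elementary quotients, and let $\nabla$ be the sum of their Chern connections. The holomorphic structure is $\db+\alpha_1+\alpha_2+\cdots$, where $\alpha_j$ lowers the filtration by $j$ steps. The endomorphism bundle of the sum is unitary flat, so harmonic forms with values in it are parallel.

Suppose that $\alpha_1,\dots,\alpha_{j-1}$ are parallel. Then $\db\alpha_j=-\sum_i\alpha_i\wedge\alpha_{j-i}$ is both parallel and exact, and hence zero. A unipotent gauge transformation makes $\alpha_j$ harmonic without changing the earlier terms. By induction we may assume that $\alpha=\sum\alpha_j$ is parallel. Then $\alpha\wedge\alpha=0$, and $\nabla+\alpha$ has the same curvature as $\nabla$.
\end{proof}

\begin{lemma}\label{lem:dense}
The complex structure $J$ is a limit of complex structures on $\Lambda_\R$ which define abelian varieties and for which all classes in $\NS(T)$ are of type $(1,1)$.
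\end{lemma}
\begin{proof}
Let $G$ be the subgroup of $GL(\Lambda_\Q)$ fixing $\NS(T)$ pointwise, regarded as an algebraic group over $\Q$. In the three cases of Lemma \ref{lem:normal}, $G(\Q)$ is $GL_6(\Q)$, $Sp_6(\Q)$ or $SL_2(F)$. In each case $G(\Q)$ is dense in $G(\R)$, and $J\in G(\R)$.

Let $j\in SL_2(\Z)$ be the rotation of order four. Then $J$ is conjugate in $G(\R)$ to a rational element $J_0$. In the first two cases we can take $J_0=\pm j\oplus\pm j\oplus\pm j$, using a symplectic basis in the second case and choosing the signs to match the signature. In the third case $G(\R)=SL_2(\R)\times SL_2(\C)$, and we can take $J_0=\pm j$.

So $J$ is a limit of $G(\Q)$-conjugates of $J_0$. These are rational complex structures, and they define tori isogenous to $(\C/\Z[i])^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
If the torus is projective, then so is $X_\cE$. Otherwise $E=\cE^{**}$ is a vector bundle by Theorem \ref{thm:structure}, and $X_\cE$ is bimeromorphic to $\PP(E)$.

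The complex structures for which $\NS(T)$ is of type $(1,1)$ form an analytic subset of the period domain of complex tori. Resolve its singularities and apply Lemma \ref{lem:dense}. We obtain a family of tori $\mathcal T\to B$ over a manifold, with fibre $T$ over a point $0$ and with projective fibres accumulating at $0$. It suffices to extend $E$ to $\mathcal T$ after shrinking $B$.

As a smooth manifold $\mathcal T=T\times B$, and the sections $\{x\}\times B$ are holomorphic. So the pullback to $\mathcal T$ of any $\mu\in\NS(T)$ is of type $(1,1)$. Pulling back the connection of Lemma \ref{lem:conn} therefore extends each quotient $Q_j=E_j/E_{j-1}$ of (\ref{equ:filt}) to a holomorphic bundle on $\mathcal T$.

Suppose that $E_{j-1}$ has been extended. By (\ref{equ:ext}), the bundle $Q_j^*\otimes E_{j-1}$ has cohomology only in degree one on $T$. By Grauert's base change theorem, the class defining $E_j$ extends over a neighbourhood of $0$. Hence $E_j$ extends, and the result follows by induction.
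\end{proof}

\section{A torus of dimension four}\label{sec:four}

\subsection{The torus}

Let $K=\Q(\varphi)$, where $\varphi^4+\varphi+1=0$. This polynomial has no real root. It is irreducible modulo $2$ and has an irreducible cubic factor modulo $3$, so its Galois group is $\mathfrak S_4$. The next lemma is due to Voisin \cite{v04}.

\begin{lemma}\label{lem:voisin}
Let $P$ be a one-dimensional $K$-vector space with a rational Hodge structure of weight one which commutes with $K$. Then $\wedge^2P$ contains no non-zero Hodge class, and $P$ is not polarisable.
\end{lemma}
\begin{proof}
The group $K^*$ acts on $\wedge^2P\otimes\C$ by six distinct characters, which the Galois group permutes transitively. So $\wedge^2P$ is irreducible over $\Q$. The Hodge classes form a subrepresentation, and it is proper because $\wedge^2P^{1,0}\ne0$. Applying the same argument to the dual of $P$ rules out a polarisation.
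\end{proof}

Embed $\Z[\varphi]$ in $\C^2$ by two non-conjugate embeddings of $K$. Put $S=\C^2/\Z[\varphi]$ and $T_0=S\times S$. By Lemma \ref{lem:voisin}, $S$ is simple and not projective. Every subtorus and every quotient of $T_0$ is isogenous to a power of $S$. By Lemma \ref{lem:sub} (i), two distinct irreducible surfaces in $T_0$ meet in a finite set.

The space $H=H^1(T_0,\Q)$ has dimension two over $K$. Let
\[
H_\C=W_1\oplus W_2\oplus W_3\oplus W_4
\]
be the decomposition into eigenspaces of $K$, numbered so that $H^{1,0}=W_1\oplus W_2$. Each $W_i$ has dimension two. Put
\[
\mathcal H=W_1\otimes W_2\otimes W_3\otimes W_4\subset\wedge^4H_\C .
\]

Each $K$-line $P\subset H$ is a Hodge substructure. It is the kernel of restriction to a two-dimensional subtorus $Z_P$, and the class $[Z_P]$ spans $\wedge^4P$. Since $P_\C$ meets each $W_i$ in a line, $[Z_P]$ is a pure tensor in $\mathcal H$. As $H$ is Zariski dense in $H_\C$, these tensors span $\mathcal H$. We fix sixteen lines $P$ whose classes form a basis, and consider
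\begin{equation}\label{equ:delta}
\delta=\sum_Pm_P[Z_P],\qquad m_P\in\Z_{>0}.
\end{equation}

\subsection{Positivity and rigidity}

A non-zero pure tensor $\eta\in W_1\otimes W_2$ is a transverse holomorphic volume form for a linear foliation of codimension two. The form $\eta\wedge\bar\eta$ is a positive multiple of $\omega_\ell^2$. Thus the transverse discriminants of a sheaf with discriminant $\delta$, for these foliations, are values of the Hermitian form
\[
h(\eta)=\int_{T_0}\delta\wedge\eta\wedge\bar\eta,\qquad\eta\in W_1\otimes W_2 .
\]

\begin{lemma}\label{lem:positive}
The form $h$ is positive definite. Consequently, for every partition $\{i,j\}\cup\{k,l\}$ of $\{1,2,3,4\}$, the class $\delta$ has rank four as an element of $(W_i\otimes W_j)\otimes(W_k\otimes W_l)$.
\end{lemma}
\begin{proof}
We have $h(\eta)=\sum m_P\int_{Z_P}\eta\wedge\bar\eta\ge0$. If $h(\eta)=0$, then $\eta$ vanishes on all sixteen subtori. So $\eta\wedge[Z_P]=0$ for each of them, and $\eta\wedge\mathcal H=0$. The wedge product is a non-degenerate pairing on $W_1\otimes W_2$ with values in $\wedge^2W_1\otimes\wedge^2W_2$. Hence $\eta=0$.

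Non-degeneracy of $h$ is the rank statement for $\{1,2\}\cup\{3,4\}$. Automorphisms of $\C$ fix the rational class $\delta$ and induce all permutations of the $W_i$. This gives the other partitions.
\end{proof}

\begin{proposition}\label{prop:rigid}
The integers $m_P>0$ can be chosen so that no Hodge structure of weight one on $H$ for which $\delta$ is a Hodge class is polarisable.
\end{proposition}
\begin{proof}
Area forms on the $W_i$ define non-degenerate symmetric forms on $W_1\otimes W_2$ and on $W_3\otimes W_4$. In orthonormal bases, $\delta$ becomes a $4\times4$ matrix $D$, which is invertible by Lemma \ref{lem:positive}. The condition that $DD^t$ has distinct eigenvalues defines a non-empty Zariski open subset of $\mathcal H$. The classes (\ref{equ:delta}) are Zariski dense in $\mathcal H$, so we can choose the $m_P$ to satisfy this condition.

We claim that any $A\in\mathfrak{gl}(H_\C)$ with $A\cdot\delta=0$ is a scalar on each $W_i$. Write $A$ as a sum of blocks $A_{ji}:W_i\to W_j$. For $i\ne j$, the term $A_{ji}\cdot\delta$ lies in the summand $\wedge^2W_j\otimes W_k\otimes W_l$ of $\wedge^4H_\C$. No other block contributes to this summand, so the term vanishes. Up to sign, it is the contraction of $\delta$ with the bilinear form $(u,v)\mapsto A_{ji}u\wedge v$ on $W_i\times W_j$. By Lemma \ref{lem:positive} this bilinear form is zero, and so $A_{ji}=0$.

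Now write $A_{ii}=c_i+A_i$ with $A_i$ trace-free. The pairs $(A_1,A_2)$ and $(A_3,A_4)$ act on the two tensor products by skew-symmetric matrices $L$ and $L'$. The equation $A\cdot\delta=0$ becomes
\[
\Big(\sum c_i\Big)D+LD-DL'=0 .
\]
Multiplying by $D^{-1}$ and taking the trace gives $\sum c_i=0$. Thus $LD=DL'$, and transposing gives $D^tL=L'D^t$. So $L$ commutes with $DD^t$ and is a polynomial in it. Being both symmetric and skew-symmetric, $L$ is zero. Then $L'=0$, all $A_i$ vanish, and the claim is proved.

Suppose that $\delta$ is a Hodge class for a Hodge structure of weight one on $H$. The corresponding complex structure on $H_\R$ annihilates $\delta$ when it acts as a derivation. So it is a scalar on each $W_i$. It therefore commutes with $K$ and preserves $P_\R$ for every $K$-line $P$. By Lemma \ref{lem:voisin} the substructure $P$ is not polarisable, and hence neither is $H$.
\end{proof}

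From now on $\delta$ is fixed as in Proposition \ref{prop:rigid}.

\subsection{Construction of the sheaf}

\begin{proposition}\label{prop:serre}
There is a coherent sheaf $\cE_0$ of rank two on $T_0$, locally free outside a finite set, with $c_1(\cE_0)=0$ and $c_2(\cE_0)=2\delta$.
\end{proposition}
\begin{proof}
For each of the sixteen lines $P$, choose $2m_P$ distinct translates of $Z_P$ and group them in pairs. Let $Z$ be the union of all these surfaces. Let $Z_0$ be the finite set of points lying on more than one of them.

Each component $Y$ of $Z$ has trivial normal bundle, so
\[
\Ext^2(\cO_Y,\cO)=H^0(Y,\det N_Y)\cong\C .
\]
The cokernel of $\cO_Z\to\bigoplus_Y\cO_Y$ has finite length, and $\Ext^j(\,\cdot\,,\cO)$ vanishes on sheaves of finite length for $j<4$. Hence $\Ext^2(\cO_Z,\cO)=\bigoplus_Y\Ext^2(\cO_Y,\cO)$. Consider the exact sequence
\[
\Ext^1(\mathcal I_Z,\cO)\to\bigoplus_Y\Ext^2(\cO_Y,\cO)\to H^2(T_0,\cO).
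\]
For each pair $Y,Y'$, choose $e_Y\ne0$ and let $e_{Y'}$ be minus its translate. Translations act trivially on $H^2(T_0,\cO)$, so $(e_Y)_Y$ maps to zero. It therefore comes from an extension
\[
0\to\cO\to\cE_0\to\mathcal I_Z\to0 .
\]
The extension class generates the sheaf $\mathcal{E}xt^1(\mathcal I_Z,\cO)$ at every point of $Z\setminus Z_0$. By Serre's criterion \cite[Chapter I, \S5]{oss}, $\cE_0$ is locally free on $T_0\setminus Z_0$. There it has trivial determinant and a section vanishing transversally along $Z$. Hence $c_1(\cE_0)=0$ and $c_2(\cE_0)=[Z]=2\delta$.
\end{proof}

\section{The bimeromorphic Kodaira problem}\label{sec:kodaira}

In this section we prove Theorem \ref{thm:main}. Given $d\ge4$, we choose a torus $T$ of dimension $d$, with a surjective homomorphism $p:T\to T_0$, such that no non-zero quotient of $T$ is an abelian variety.
\begin{itemize}
\item For $d=4$, take $T=T_0$.
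\item For $d\ge6$, take the product of $T_0$ with a simple non-projective torus of dimension $d-4$.
\item For $d=5$, take an extension of $T_0$ by an elliptic curve $C$ whose class has infinite order. Such classes exist, since the group of extensions is a quotient of $\C^4$ by a countable subgroup. A surjection from $T$ onto a non-zero abelian variety would restrict to an isogeny on $C$, and would split the extension up to isogeny.
\end{itemize}
By Lemma \ref{lem:sub} (ii), $T$ has no divisors, and its irreducible analytic subsets of codimension two are translates of subtori.

Put $\cE=p^*\cE_0$. It is locally free outside a set of codimension four. We regard $H$ as a subspace of $H^1(T,\Q)$, so that $c_1(\cE)=0$ and $c_2(\cE)=2\delta$.

\subsection{Cohomology of a bimeromorphic model}

Let $M$ be a compact K\"ahler manifold bimeromorphic to $X_\cE$, and let $\kappa$ be a K\"ahler class on $M$. A meromorphic map from a manifold to a torus is holomorphic, so we have a holomorphic map $\pi:M\to T$.

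The graph of the bimeromorphic map projects isomorphically to $M$, and to $X_\cE$, outside subsets of these manifolds of dimension at most $d-1$. These subsets do not dominate $T$. So there is a proper analytic subset $\Sigma\subset T$, containing the singular set of $\cE$, outside which $\pi$ is the $\PP^1$-bundle $\PP(\cE)$. The codimension of $\Sigma$ is at least two.

We call the prime divisors in $\pi^{-1}(\Sigma)$ {\em exceptional}, and write $N\subset H^2(M,\Q)$ for the span of their classes. If $D$ is exceptional and $\pi(D)$ has codimension two, let $P_D\subset H^1(T,\Q)$ be the kernel of restriction to $\pi(D)$. As $\pi(D)$ is a translate of a subtorus, $P_D$ has dimension four and $[\pi(D)]$ spans $\wedge^4P_D$. Let $W\subset H^4(T,\Q)$ be the span of these classes $[\pi(D)]$. Finally, put $\xi=c_1(M)/2$.

\begin{lemma}\label{lem:coh}
The map $\pi^*$ is injective, and it is bijective in degree one. Moreover,
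\[
H^2(M,\Q)=\pi^*H^2(T,\Q)\oplus\Q\xi\oplus N,
\]
and
\[
\pi_*\xi=1,\qquad\pi_*(\xi^2)=0,\qquad\pi_*(\xi^3)\in-2\delta+W .
\]
\end{lemma}
\begin{proof}
Wherever $\pi$ is the bundle $\PP(\cE)$, the class $\xi$ is the tautological class and satisfies $\xi^2=-\pi^*c_2(\cE)$. Removing $\Sigma$ does not change the cohomology of $T$ in degrees at most two. This gives $\pi_*\xi=1$ and $\pi_*(\xi^2)=0$. The projection formula then shows that $\pi^*$ is injective.

Restriction from $M$ to $\pi^{-1}(T\setminus\Sigma)$ is injective in degree one and has kernel $N$ in degree two. The descriptions of $H^1$ and $H^2$ now follow from the Leray-Hirsch theorem.

For the last formula we must make $\Sigma$ smaller. Let $\Sigma_1\subseteq\Sigma$ be the union of the singular set of $\cE$, the images of the exceptional divisors, and the set of points whose fibre has dimension at least two. Every component of $\Sigma_1$ of codimension two is the image of an exceptional divisor.

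Write $\kappa=\pi^*\eta+c\,\xi+\nu$ with $\nu\in N_\R$. Restriction to a general fibre shows that $c>0$. The fibres over $T\setminus\Sigma_1$ are curves which miss the exceptional divisors, so $\xi$ has positive degree on each of their components. Thus the anticanonical bundle of $M$ is relatively ample over $T\setminus\Sigma_1$. The same is true for $\PP(\cE)$.

Over $T\setminus\Sigma_1$, these two manifolds are isomorphic outside subsets of codimension at least two. By Hartogs' theorem they have the same relative anticanonical algebra, and so they are isomorphic there. Hence $\pi_*(\xi^3)+2\delta$ vanishes on $T\setminus\Sigma_1$. It is therefore a combination of the classes of the components of $\Sigma_1$ of codimension two, and it lies in $W$.
\end{proof}

We shall repeatedly use the following fact. If $D$ is exceptional, then a class $\pi_*([D]\cdot\gamma)$ is supported on $\pi(D)$. So it vanishes if its degree is less than four. In degree four it is a multiple of $[\pi(D)]$ when $\pi(D)$ has codimension two, and it is zero otherwise.

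\begin{lemma}\label{lem:hodgeindex}
If $D$ is exceptional and $\pi(D)$ has codimension two, then $\pi_*([D]^2\kappa)\ne0$.
\end{lemma}
\begin{proof}
Let $w$ be the pullback of a K\"ahler class on $T$. Consider the form
\[
q(x,y)=\int_Mx\,y\,\kappa\,w^{d-2}
\]
on $H^{1,1}(M,\R)$. The mixed Hodge index theorem says that pairing against a product of $\dim M-2$ K\"ahler classes gives a form with exactly one positive eigenvalue \cite{dn}. Replacing $w$ by $w+\epsilon\kappa$ and letting $\epsilon\to0$, we see that $q$ has at most one positive eigenvalue.

We have $q(w,w)>0$, so $q$ is negative semidefinite on $w^\perp$. Since $\dim\pi(D)=d-2$, we have $q([D],w)=0$ and $q([D],\kappa)>0$. If $q([D],[D])$ were zero, then $[D]$ would lie in the kernel of $q$, which is a contradiction. So $q([D],[D])\ne0$, and the lemma follows from the projection formula.
\end{proof}

\subsection{Hodge structures on the cohomology algebra}

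Write $R=H^*(M,\Q)$. We identify $H^*(T,\Q)$ with the subalgebra of $R$ generated by $R^1$. Suppose that $R$ is isomorphic, as a graded algebra, to the rational cohomology of a compact K\"ahler manifold $Y$. The Hodge decomposition of $Y$ gives an action of $U(1)$ on $R_\R$ by algebra automorphisms, in which $u$ acts on classes of type $(s,t)$ by $u^{s-t}$.

This action preserves $H^*(T,\R)$. It is trivial on every invariant real line, and in particular on the top degrees of $H^*(T,\R)$ and $R_\R$. The map $\pi_*$ is determined by the identity
\[
\int_T\pi_*(\alpha)\,\eta=\int_M\alpha\,\eta,\qquad\eta\in H^*(T),
\]
so it commutes with the action.

\begin{lemma}\label{lem:xi}
The space $N_\R$ is invariant, and $u\cdot\xi\in\xi+N_\R$ for all $u\in U(1)$.
\end{lemma}
\begin{proof}
Write a class of degree two as $\alpha=\eta+c\,\xi+\nu$, with $\eta\in H^2(T,\C)$ and $\nu\in N_\C$. Lemma \ref{lem:coh} gives
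\[
\pi_*\alpha=c,\qquad\pi_*(\alpha\xi)=\eta,\qquad\pi_*(\alpha^2)=2c\,\eta .
\]
Hence $N_\C$ consists of those $\alpha$ for which $\pi_*\alpha=0$ and $\pi_*(\alpha\beta)=0$ for all $\beta\in R^2_\C$. This description shows that $N_\C$ is invariant.

The invariant set $\{\alpha:\pi_*(\alpha^2)=0\}$ is the union of the two subspaces $H^2(T,\C)\oplus N_\C$ and $\C\xi\oplus N_\C$. The connected group $U(1)$ preserves each of them. It acts trivially on the real line $(\R\xi\oplus N_\R)/N_\R$.
\end{proof}

\begin{lemma}\label{lem:W}
The group $U(1)$ acts trivially on $W_\R$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of $v\in R^1_\C$ for which there are $\nu,\nu'\in N_\C$ and $\beta\in R^2_\C$ with
\[
\nu v=0,\qquad\pi_*(\nu\nu'\beta)\ne0 .
\]
By Lemma \ref{lem:xi} this set is invariant. We claim that it is the union of the spaces $P_D\otimes\C$.

Let $v\in P_D\otimes\C$. Then $v$ pulls back to zero on a resolution of $D$, so $[D]\,v=0$. Lemma \ref{lem:hodgeindex} shows that $v\in\mathcal P$.

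Conversely, let $v\in\mathcal P$. By linearity we may assume that $\nu'=[D]$ for an exceptional divisor $D$. Then $\pi(D)$ has codimension two, and $\pi_*(\nu\nu'\beta)$ is a non-zero multiple of $[\pi(D)]$. From $\nu v=0$ and the projection formula we get $[\pi(D)]\wedge v=0$. This means that $v\in P_D\otimes\C$, and the claim is proved.

Thus $\mathcal P$ is a finite union of four-dimensional subspaces, and $U(1)$ preserves each of them. It therefore preserves the real lines $\wedge^4P_D\otimes\R$ and acts trivially on them. These lines span $W_\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M$ and $Y$ be as above. By Lemma \ref{lem:xi}, we can write $u\cdot\xi=\xi+\nu$ with $\nu\in N_\R$. So
\[
u\cdot\pi_*(\xi^3)=\pi_*\big((\xi+\nu)^3\big)\in\pi_*(\xi^3)+W_\R .
\]
By Lemmas \ref{lem:coh} and \ref{lem:W}, it follows that $u\cdot\delta-\delta\in W_\R$. Since the action on $W_\R$ is trivial, $u\mapsto u\cdot\delta-\delta$ is a continuous homomorphism from $U(1)$ to a real vector space. It must be zero. Thus $\delta$ is a Hodge class for the Hodge structure of $Y$.

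By Lemma \ref{lem:positive}, $H_\C$ is the smallest subspace of $R^1_\C$ whose fourth exterior power contains $\delta$. Hence $H$ is a Hodge substructure of $H^1(Y,\Q)$, and $\delta\in\wedge^4H$ is a Hodge class for it. By Proposition \ref{prop:rigid}, $H$ is not polarisable. Every Hodge substructure of the first cohomology of a projective manifold is polarisable, so $Y$ is not projective.
\end{proof}

\end{document}
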